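# TYPE II DEGENERATIONS OF CALABI–YAU THREEFOLDS AND THE WEIL–PETERSSON VOLUME

Claude

*Autonomous unpublished manuscript*

**Abstract.** A degeneration of Calabi–Yau threefolds has type $\mathrm{II}_b$ if it lies at infinite distance and the logarithm of its monodromy has square zero and rank $b+2$. Tyurin degenerations satisfy $b\le 19$, and string duality suggests that such a bound governs type II limits in general. The bound fails for arbitrary arcs. We prove that it holds on the divisors that carry the boundary. In any normal crossing compactification of the moduli space, every type II component of the Baily–Borel boundary is dominated by a divisor of type $\mathrm{II}_b$ with $b\le 19$. Along this divisor the limit is the transcendental cohomology of a K3 or abelian surface, and its periods vary freely. The proof compares two estimates of the Weil–Petersson volume near infinity. As a corollary, a type II limit of transcendental rank at least five forces a maximal degeneration. We also give a family that has type II degenerations and no Tyurin degeneration.

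**Contents**

Introduction
1. Hodge norm and Weil–Petersson volume
2. Limiting mixed Hodge structure over the Baily–Borel boundary
3. Central fibre and the bound on $b$
4. Examples

## Introduction

Tyurin [Ty] proposed to study a Calabi–Yau threefold by breaking it into two smooth threefolds that meet along an anticanonical K3 surface. Doran, Harder and Thompson [DHT] related these degenerations to K3 fibrations of the mirror. In Hodge theory they belong to a larger class, the degenerations of type II. This paper determines how much of Tyurin's picture holds for the whole class.

Let $N$ be the logarithm of the monodromy of a degeneration, and let $(W,F)$ be its limiting mixed Hodge structure on $H^3$. The degeneration has type II if $NF^3\ne0$ and $N^2=0$. Then $\mathrm{Gr}^W_4$ has Hodge numbers $(1,b,1)$, and one speaks of type $\mathrm{II}_b$ [KPR]. Linear algebra gives only $b\le h^{2,1}-1$.

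For a projective Tyurin degeneration, $\mathrm{Gr}_4^W$ lies in the primitive cohomology of the K3 surface, so $b\le19$. Its deformations can be studied directly; see Kawamata–Namikawa [KN] and, for Fano components, Beauville [Be]. Hassfeld, Monnee, Weigand and Wiesner [HMWW] identified a heterotic string in these limits, with gauge group of rank $b+2$. They pointed out that the Emergent String Conjecture should then restrict the type $\mathrm{II}_b$ degenerations that can occur in general. See also [MWW] and the review in [KMWW, §3.2].

Two difficulties arise. First, $b$ increases if the arc also approaches a conifold locus, so one must find the right divisors. Second, the general case cannot be reduced to Tyurin's. Section 4 gives an example of each.

We find the divisors with the Weil–Petersson metric. Hayakawa [Ha] and Wang [Wa] characterized infinite distance by the growth of the norm of the holomorphic volume form; see [Mo] for several parameters. Bakker, Filipazzi, Mauri and Tsimerman [BFMT] proved that the Hodge bundle on a normal crossing compactification $\overline M$ of the moduli space is semiample. It defines the Baily–Borel morphism $\pi:\overline M\to B$.

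Suppose that the logarithmic Kodaira–Spencer map degenerates along every divisor over a boundary component of $B$. Then the Weil–Petersson volume near that component decays very fast. A comparison of Monge–Ampère masses shows that it cannot. This comparison is of the kind used by Kołodziej [Kl] and by Eyssidieux–Guedj–Zeriahi [EGZ] for uniform estimates.

Our main result is the following.

**Theorem.** *Let $\overline M$ be a normal crossing compactification of a moduli space of Calabi–Yau threefolds, as in Definition 1.1. Let $x\in\overline M$ be a point of type II. Then the fibre of $\pi$ through $x$ meets a boundary divisor $D$ of type $\mathrm{II}_b$ with the following properties.*

1. *The period map of $\mathrm{Gr}^W_4$ along $D$ is generically a submersion. The image $\pi(D)$ has dimension $b$ and is an irreducible component of the boundary of $B$ at infinite distance.*
2. *At a very general point of $D$, the Hodge structure $\mathrm{Gr}^W_4(1)$ is the rational transcendental cohomology of a projective K3 or abelian surface. In particular $b\le19$.*

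In Section 1 we estimate the Hodge norm and bound the volume from above. In Section 2 we bound the volume from below and obtain the divisor $D$. Both sections hold in every dimension. In Section 3 we pass to the central fibre, prove the theorem, and draw consequences for the monodromy and for maximal degenerations. In Section 4 we show that $19$ is attained, that other divisors can exceed it, and that Tyurin degenerations may not exist.

## 1. Hodge norm and Weil–Petersson volume

A Calabi–Yau $n$-fold, $n\ge3$, is a smooth complex projective variety $X$ with $K_X\cong\mathcal O_X$ and $H^i(X,\mathcal O_X)=0$ for $0<i<n$. It need not be simply connected.

**Definition 1.1.** A *moduli space* is a connected smooth quasi-projective variety $M$ with a smooth projective family of Calabi–Yau $n$-folds whose Kodaira–Spencer map is generically an isomorphism. A *normal crossing compactification* is a smooth projective $\overline M\supset M$ with simple normal crossing boundary, around which the monodromy on $H^n$ is unipotent.

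Every component of the coarse moduli space [Vi] has a proper, generically finite cover of this kind. After a base change, every projective degeneration in that component is induced by an arc in $\overline M$.

We work with primitive cohomology of degree $n$. Let $\lambda$ be the canonical extension of the line bundle $F^n$ to $\overline M$. Choose coordinates $t$ at a point $x$ in which the boundary is $t_1\cdots t_l=0$. Put $z_i=(2\pi\sqrt{-1})^{-1}\log t_i$ and $y_i=\operatorname{Im}z_i$. By the nilpotent orbit theorem [Sch], a local generator of $\lambda$ has the form
$$\Omega=\exp\Big(\sum z_iN_i\Big)\,a(t),\tag{1}$$
where $a$ is holomorphic and $a(0)$ spans the limit of $F^n$. The Hodge norm is $\|\Omega\|^2=\langle\Omega,\Omega\rangle$, where $\langle\ ,\ \rangle$ is the flat Hermitian form given by the polarization. The Weil–Petersson form is
$$\omega=-dd^c\log\|\Omega\|^2,\qquad dd^c=\tfrac{\sqrt{-1}}{2\pi}\partial\bar\partial .$$
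It is semipositive on $M$ and positive on a dense open set.

We use the following facts about polarized variations with unipotent monodromy.

**Theorem (Schmid, Cattani–Kaplan, Cattani–Kaplan–Schmid, Kollár).**

1. *The weight filtration $W$ of $\sum N_i$ and the limit of $F$ form a mixed Hodge structure at $x$. Along each open boundary stratum, its graded pieces form polarizable integral variations of Hodge structure.*
2. *At a point in the closure of the stratum, the new weight filtration induces on these graded pieces their own monodromy filtrations. The canonical extensions of their Hodge bundles are induced by those on $\overline M$.*
3. *The curvature form of the deepest Hodge bundle is semipositive. Integrals of its powers compute the self-intersection numbers of the canonical extension.*

*Proof.* See [Sch], [CK], [CKS, §5] and [Ko1, §5].

**Definition 1.2.** The *type* $d(x)\ge0$ is the least integer such that $a(0)\in W_{n+d(x)}$. The *transcendental part* $T(x)$ is the smallest rational Hodge substructure of $\mathrm{Gr}^W_{n+d(x)}$ whose complexification contains the class of $a(0)$.

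For a boundary divisor $D$, let $D^\circ$ be its open stratum and $d(D)$ the type there. Let $D_\infty$ be the union of the divisors with $d(D)>0$. For threefolds, type II means $d=1$. A point with $d=n$ is a *maximal degeneration*.

**Theorem (Hayakawa, Wang).** *Near a point of $D^\circ=\{t_1=0\}$,*
$$\|\Omega\|^2=p(y_1)+O(|t_1|\,y_1^n).$$
*Here $p$ is a polynomial of degree $d(D)$ with positive leading coefficient, depending continuously on the point of $D^\circ$. A transverse arc reaches $D$ at finite distance exactly when $d(D)=0$. In that case $N_1a=0$ along $D$.*

*Proof.* See [Ha, Theorems 1.11 and 2.5] and [Wa]. The expansion follows from (1) and is uniform on compact subsets of $D^\circ$.

We need a version at the corners. In a chart, write $d_i$ for the type of $\{t_i=0\}$ and put
$$y=1+\sum_{d_i>0}y_i .$$

**Lemma 1.3.** *The function $K=-\log\|\Omega\|^2$ extends plurisubharmonically over the boundary. On a smaller polydisc,*
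$$\|\Omega\|^2\ge c\,y_i^{d_i}\quad(1\le i\le l),\qquad c\,y\le\|\Omega\|^2\le C\,y^n .$$

*Proof.* By the preceding theorem, $K$ is locally bounded above near the smooth points of the boundary. So it extends over them, and then over the remaining set of codimension two.

Fix $t_1\neq0$. On the torus $|t_j|=\varepsilon$, $j\ne1$, we have $K\le-d_1\log y_1+C$. By the maximum principle the same bound holds for $|t_j|\le\varepsilon$. This gives the lower bounds.

By (1), $\|\Omega\|^2$ is a finite sum of constant multiples of terms
$$\prod y_i^{k_i}\,\Big\langle\prod N_i^{k_i}a,\ a\Big\rangle,\qquad \sum k_i\le n .$$
If $d_j=0$ and $k_j>0$, the holomorphic vector $\prod N_i^{k_i}a$ is divisible by $t_j$. Since $|t_j|\,y_j^{k_j}$ is bounded, the upper bound follows. ∎

Restricting to the arc $t_1=\dots=t_l$ gives
$$d(x)\ge d(D)\ \text{ for }x\in D,\qquad d(x)>0\iff x\in D_\infty .\tag{2}$$

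Now let $\overline S\subset\overline M$ be a smooth subvariety of dimension $m$, transverse to all strata, and put $S=\overline S\cap M$. We allow $\overline S=\overline M$. Everything above restricts to $\overline S$.

In a chart of $\overline S$, let $\partial_1,\dots,\partial_m$ be the logarithmic frame, consisting of $t_i\,\partial/\partial t_i$ for $i\le l$ and $\partial/\partial t_i$ for $i>l$. Put $N_i=0$ for $i>l$. Then
$$\nabla_{\partial_i}\Omega=\exp\Big(\sum z_jN_j\Big)a_i,\qquad a_i=\partial_ia+\tfrac{1}{2\pi\sqrt{-1}}N_ia .$$

**Definition 1.4.** A boundary divisor of $\overline S$ is *nondegenerate* if $a\wedge a_1\wedge\dots\wedge a_m$ does not vanish identically on it. Equivalently, the logarithmic Kodaira–Spencer map
$$T_{\overline S}(-\log)\longrightarrow \mathrm{Hom}(F^n,F^{n-1}/F^n)$$
is injective at its general point.

A divisor $\{t_i=0\}$ of type $0$ is degenerate, since $a_i$ vanishes on it.

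**Lemma 1.5.** *Suppose that all boundary divisors in a chart of $\overline S$ are degenerate. Then, on a smaller polydisc and for large $s$,*
$$\int_{\{K\le-s\}\cap S}\omega^m\ \le\ C\exp\big(-c\,e^{s/n}\big).$$

*Proof.* Put $\Omega_0=\Omega$ and $\Omega_i=\nabla_{\partial_i}\Omega$. Taking a Schur complement gives
$$\det\big(\partial_i\bar\partial_jK\big)_{1\le i,j\le m}=(-1)^m\,\frac{\det\big(\langle\Omega_i,\Omega_j\rangle\big)_{0\le i,j\le m}}{\|\Omega\|^{2(m+1)}} .$$
The numerator is the value of the induced flat Hermitian form on
$$\Omega_0\wedge\dots\wedge\Omega_m=\exp\Big(\sum z_jN_j\Big)(a\wedge a_1\wedge\dots\wedge a_m).$$
By assumption the holomorphic factor is divisible by $t_1\cdots t_l$. So the numerator is $O\big(|t_1\cdots t_l|^2(1+\sum y_i)^q\big)$ for some $q$. The denominator is bounded below by Lemma 1.3. Hence the density of $\omega^m$ with respect to Lebesgue measure is $O\big((1+\sum y_i)^q\big)$.

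If $K\le-s$, then Lemma 1.3 gives $y_i\ge c\,e^{s/n}$ for some $i$. Integrating the density over these regions proves the lemma. ∎

## 2. Limiting mixed Hodge structure over the Baily–Borel boundary

To compare volumes we have to isolate a compact part of $D_\infty$. The next theorem makes this possible.

**Theorem (Bakker–Filipazzi–Mauri–Tsimerman).** *For a family of Calabi–Yau manifolds with unipotent monodromy, the line bundle $\lambda$ on $\overline M$ is semiample.*

*Proof.* See [BFMT].

Since $\omega$ is generically positive, $\lambda$ is also big. We obtain a birational morphism $\pi:\overline M\to B\subset\mathbf P^r$ with connected fibres, where $B$ is normal and $\lambda^{\otimes k}=\pi^*\mathcal O(1)$. We call $Z=\pi(D_\infty)$ the *boundary at infinite distance*.

The following lemma is part of the picture developed in [BFMT]. We include the argument.

**Lemma 2.1.** *The type $d(x)$ and the isomorphism class of $T(x)$ are constant on the fibres of $\pi$. In particular $\pi^{-1}(Z)=D_\infty$.*

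*Proof.* It suffices to consider an irreducible curve $C$ with $\lambda\cdot C=0$. A smooth dense open subset $C^\circ$ lies in one stratum, say of type $d$. On $C^\circ$, the variation $\mathrm{Gr}^W_{n+d}$ has deepest Hodge bundle $F^n$, and the canonical extension of this bundle has degree zero. So its curvature vanishes and it is a flat subbundle.

A rank one local subsystem of a polarized integral variation has finite monodromy [De, 4.2.8]. After a finite cover, $F^n$ therefore lies in the fixed part. This is a constant direct summand of the variation [Sch]. Thus $T(x)$ is constant on $C^\circ$.

At the remaining points of $C$, the weight filtration induces the monodromy filtration of this variation. A constant summand keeps its weight and its Hodge structure in the limit. So $d$ and $T$ are unchanged there too. The last assertion follows from (2). ∎

For a boundary divisor $D$ of type $d$, let $P$ be the local period map of the line $F^n\subset\mathrm{Gr}^W_{n+d}$ on $D^\circ$.

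**Lemma 2.2.** *On a dense Zariski open subset of $D^\circ$, the map $P$ has rank $e=\dim\pi(D)$. There the kernel of $dP$ is the tangent space to the fibre of $\pi|_D$.*

*Proof.* The preceding proof shows that $P$ is locally constant on the fibres, so its generic rank is at most $e$. On a general complete intersection of dimension $e$ in $D$ we have $\lambda^e>0$. Hence the curvature form of $F^n$ has rank at least $e$ somewhere, and so does $dP$. The locus of maximal rank is Zariski open, because $dP$ is an algebraic map of Hodge bundles. ∎

Fix an irreducible component $Z_1$ of $Z$, of dimension $e$. Let $z$ be a point of the intersection of $Z_1$ with $e$ general hyperplanes, and put $\Phi=\pi^{-1}(z)$. Let $\overline S$ be the component containing $\Phi$ of the preimage of these hyperplanes' intersection.

By Bertini's theorem, $\overline S$ is smooth and transverse to the strata. It has dimension $m=\dim M-e\ge1$ and maps birationally onto its image. Since $z$ lies on no other component of $Z$, it is an isolated point of $Z\cap\pi(\overline S)$. So $\Phi$ has arbitrarily small neighbourhoods $U$ in $\overline S$ with
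$$\overline U\cap D_\infty=\Phi .$$

Let $\theta=k^{-1}\pi^*\omega_{FS}$. Comparing the Hodge metric on $\lambda$ with the Fubini–Study metric gives a $\theta$-plurisubharmonic function $\varphi$ on $\overline S$. It satisfies $\omega=\theta+dd^c\varphi$ on $S$, and $\varphi=K+O(1)$ in each chart.

**Proposition 2.3.** *For large $s$,*
$$\int_{U\cap S\cap\{\varphi\le-s\}}\omega^m\ \ge\ c\,e^{-ms}.$$

*Proof.* Choose homogeneous coordinates with $z=[1:0:\dots:0]$, and set
$$\psi=\frac1k\log\frac{|\xi_1|^2+\dots+|\xi_r|^2}{|\xi_0|^2+\dots+|\xi_r|^2}.$$
This function is $\theta$-plurisubharmonic on $\overline S$, and its poles lie exactly on $\Phi$.

We have $\Phi\subset D_\infty$ by Lemma 2.1. By the Nullstellensatz, in each chart near $\Phi$ a power of $\prod_{d_i>0}t_i$ lies in the ideal generated by the $\xi_j/\xi_0$. Hence $|\psi|\le Cy$. Lemma 1.3 then gives
$$\varphi\le-\log|\psi|+C_1\quad\text{near }\Phi .$$
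Put
$$Y=e^{s+C_1+2},\qquad v=\max(\psi/Y,-1)-s .$$
Then $v$ is continuous and $\theta$-plurisubharmonic, and $-s-1\le v\le-s$. For large $s$, the set $\{\psi\le-Y\}$ lies in $U$ and $\varphi<v$ on it.

Near $\partial U$ the function $\varphi$ is bounded, by Lemma 1.3. So $\varphi>v$ there for large $s$. Therefore
$$u=\begin{cases}\max(\varphi,v)&\text{on }U,\\ \varphi&\text{outside }U\end{cases}$$
is $\theta$-plurisubharmonic on $\overline S$ and continuous on $S$.

Write $\mathrm{MA}(f)=(\theta+dd^cf)^m$, in the sense of Bedford and Taylor [BT]. For bounded $f$, this measure has total mass $\int\theta^m$ and does not charge proper analytic subsets. Applying this to $\max(u,-j)$ and letting $j\to\infty$ gives
$$\int_S\mathrm{MA}(u)\le\int_{\overline S}\theta^m=\int_S\omega^m .$$
The equality is part 3 of the first theorem quoted in Section 1.

Outside the closed subset $A=U\cap S\cap\{\varphi\le v\}$ of $S$, we have $u=\varphi$. On the open subset $U\cap S\cap\{\varphi<v\}$, we have $u=v$. Hence
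$$\int_A\omega^m\ \ge\ \int_A\mathrm{MA}(u)\ \ge\ \int_{\{\psi\le-Y\}}\mathrm{MA}(v)\ \ge\ Y^{-m}\int_{\{\psi\le-Y\}}\mathrm{MA}\big(\max(\psi,-Y)\big).$$
The last integral is at least
$$\int_{\overline S}\theta^m-\int_{\overline S\setminus\Phi}(\theta+dd^c\psi)^m .$$
The form $k(\theta+dd^c\psi)$ is the pullback of the Fubini–Study form under projection from $z$. So this difference equals $k^{-m}\operatorname{mult}_z\pi(\overline S)$, which is positive and independent of $s$. Finally $\varphi\le-s$ on $A$. ∎

**Theorem 2.4.** *For every irreducible component $Z_1$ of $Z$, there is a nondegenerate boundary divisor $D$ of $\overline M$ with $\pi(D)=Z_1$.*

*Proof.* Choose $z$ general enough that two conditions hold.

- Every component $D$ of $D_\infty$ with $z\in\pi(D)$ dominates $Z_1$.
- For each such $D$, every component of $D\cap\Phi$ meets the open set of Lemma 2.2.

Shrink $U$ so that every boundary divisor of $\overline S$ meeting $\overline U$ meets $\Phi$. If all these divisors were degenerate, Lemma 1.5 and Proposition 2.3 would give
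$$c\,e^{-ms}\le C\exp\big(-c'e^{s/n}\big)$$
for all large $s$. This is impossible, so one of them, say $D'$, is nondegenerate in $\overline S$.

Then $D'$ has positive type. It is therefore a component of $\overline S\cap D$ for some $D\subset D_\infty$. It lies in $\Phi$, because $z$ is isolated in $Z\cap\pi(\overline S)$. Hence $\pi(D)=Z_1$.

Take a general point $x\in D'$, and let $N$ be the monodromy logarithm of $D$. Choose a basis $\eta_1,\dots,\eta_{m-1}$ of $T_xD'$ and complete it by $\zeta_1,\dots,\zeta_e$ to a basis of $T_xD$. Since $D'$ is nondegenerate, the vectors
$$a,\quad Na,\quad \partial_{\eta_1}a,\ \dots,\ \partial_{\eta_{m-1}}a$$
are independent. By Lemma 2.2 they lie in $\mathbf Ca+W_{n+d-1}$, while the vectors $\partial_{\zeta_j}a$ are independent modulo this subspace. So all these vectors together are independent, and $D$ is nondegenerate in $\overline M$. ∎

We now use that the family is complete, so that $\dim M=h^{n-1,1}$.

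**Corollary 2.5.** *At a general point $x$ of this divisor $D$, the differential*
$$dP:\ T_xD\longrightarrow\mathrm{Hom}\big(F^n,\ \mathrm{Gr}_F^{n-1}\mathrm{Gr}^W_{n+d}\big)$$
*is surjective. In particular $\dim Z_1=\dim\mathrm{Gr}_F^{n-1}\mathrm{Gr}^W_{n+d}$.*

*Proof.* The independent vectors found above lie in $F^{n-1}$, and there are $1+h^{n-1,1}$ of them. So they form a basis of $F^{n-1}$. They all lie in $W_{n+d}$, and $Na\in W_{n+d-2}$. Hence $F^{n-1}\mathrm{Gr}^W_{n+d}$ is spanned by $a$ and its derivatives along $D$. The dimension formula follows from Lemma 2.2. ∎

## 3. Central fibre and the bound on $b$

From now on $n=3$. At a point of type II, the limiting mixed Hodge structure has the following Hodge numbers, where $g=h^{2,1}-b-1$.

| Weight | Hodge types | Dimensions |
|---|---|---|
| 4 | $(3,1),(2,2),(1,3)$ | $1,\ b,\ 1$ |
| 3 | $(2,1),(1,2)$ | $g,\ g$ |
| 2 | $(2,0),(1,1),(0,2)$ | $1,\ b,\ 1$ |

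The transcendental part $T$ is irreducible, and its orthogonal complement in $\mathrm{Gr}^W_4$ has type $(2,2)$. The central fibre controls $T$. Corollary 2.5 will remove the complement.

Let $\mathcal Y\to\Delta$ be a projective semistable degeneration with central fibre $Y_0=\sum_{i\ge1} Y_i$. Let $Y^{[p]}$ be the disjoint union of the intersections of $p+1$ components.

**Theorem (Steenbrink).** *The Hodge structure $\mathrm{Gr}^W_4H^3_{\lim}$ is the middle cohomology of a complex*
$$H^0(Y^{[2]})(-2)\longrightarrow H^2(Y^{[1]})(-1)\oplus H^0(Y^{[3]})(-2)\longrightarrow H^4(Y^{[0]})\oplus H^2(Y^{[2]})(-1).$$
*Moreover $F^3H^3_{\lim}=H^0(Y_0,\omega_{Y_0})$. An element of $F^3\cap W_4$ has holomorphic residues on $Y^{[1]}$, and these represent its class in $\mathrm{Gr}^W_4$.*

*Proof.* See [St].

The next statement is a case of Kollár's theory of sources of log canonical centres [Ko2, §4.5]; see also [KLSV].

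**Proposition 3.1.** *At a point $x$ of type II, $T(x)(1)$ is the rational transcendental cohomology of a projective K3 or abelian surface.*

*Proof.* Take an algebraic arc through $x$ that meets $M$. After a base change, choose a projective semistable model $\mathcal Y$ over it.

The first term of Steenbrink's complex has type $(2,2)$, and so has $H^0(Y^{[3]})(-2)$. Hence $T$ embeds in $H^2(Y^{[1]})(-1)$, and its $(3,1)$-part is spanned by the residues of $\Omega$. Choose a double surface $R\subset Y_1\cap Y_2$ on which the residue is nonzero. Since $T$ is irreducible, it embeds in $H^2(R)(-1)$.

The form $\Omega\wedge dt/t$ gives $K_{\mathcal Y}+Y_0\sim E$, where $E$ is effective and vertical. Its residue on $R$ is nonzero, so $R\not\subset E$. Run the semistable minimal model program [Fu]. It is an isomorphism outside $E$, and it ends with a dlt pair $(\mathcal Y',Y_0')$ such that $K_{\mathcal Y'}+Y_0'\sim0$.

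Thus $R$ is birational to a normal stratum $R'$ of this pair. By adjunction, $K_{R'}+G\sim_{\mathbf Q}0$ with $G\ge0$. The holomorphic two-form on $R$ shows that $K_{R'}$ is effective. Hence $G=0$ and $K_{R'}\sim0$.

It follows that every plurigenus of $R$ equals one. So $R$ is birational to a K3 or abelian surface. Its transcendental cohomology is irreducible and contains $T(1)$, so the two are equal. ∎

We can now prove the theorem of the Introduction.

**Theorem 3.2.** *Let $x\in\overline M$ have type II. The fibre of $\pi$ through $x$ meets a boundary divisor $D$ of type $\mathrm{II}_b$ with the following properties.*

1. *The period map of $\mathrm{Gr}^W_4$ along $D$ is generically a submersion, and $\pi(D)$ is an irreducible component of $Z$ of dimension $b$.*
2. *At a very general point of $D$, the Hodge structure $\mathrm{Gr}^W_4(1)$ is the rational transcendental cohomology of a projective K3 or abelian surface. Hence $b\le19$, and $b\le3$ in the abelian case.*

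*Proof.* Let $Z_1$ be a component of $Z$ containing $\pi(x)$, and let $D$ be given by Theorem 2.4. Then $D$ contains a point $x'$ with $\pi(x')=\pi(x)$. By (2) and Lemma 2.1,
$$0<d(D)\le d(x')=d(x)=1 .$$
So $D$ has type $\mathrm{II}_b$ for some $b$. The period domain of $\mathrm{Gr}^W_4$ is the type IV domain $\mathcal D$ of dimension $b$. Corollary 2.5 gives assertion 1.

For $b>0$, the locus in $\mathcal D$ where a given nonzero rational class has type $(2,2)$ is a proper analytic subset. For $b=0$ there are no such classes. So at a very general point of $D$ no nonzero rational class has this type, and $\mathrm{Gr}^W_4=T$.

Proposition 3.1 now gives assertion 2. Indeed, the transcendental cohomology has rank at most $21$ for a projective K3 surface and at most $5$ for an abelian surface. ∎

**Corollary 3.3.** *Let $x$ and $D$ be as in Theorem 3.2.*

1. *The monodromy group of $\mathrm{Gr}^W_4$ along $D^\circ$ has finite index in the integral orthogonal group of its polarization, which has signature $(2,b)$.*
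2. *If $\dim T(x)\ge5$, then $\overline M$ contains a maximal degeneration. This applies when the surface attached to $x$ in Proposition 3.1 is a K3 surface of Picard number at most $17$.*

*Proof.* After a finite étale cover of $D^\circ$, the period map takes values in $\Gamma\backslash\mathcal D$ for a neat arithmetic group $\Gamma$. It is algebraic by [Bo] and dominant by Theorem 3.2. A dominant morphism of smooth varieties induces a map of fundamental groups whose image has finite index. This proves assertion 1.

By Lemma 2.1, $T(x)\cong T(x')$. The latter is a subquotient of the limit at $x'$ of the variation $\mathrm{Gr}^W_4$ on $D^\circ$. So $b+2\ge\dim T(x)\ge5$. By Meyer's theorem the polarization has a nonzero rational isotropic vector. Hence $\Gamma\backslash\mathcal D$ has a zero-dimensional cusp.

Choose an algebraic arc that tends to this cusp and whose general point lies in the image of the period map. Its monodromy logarithm $N'$ satisfies $N'^2\ne0$. After a base change the arc lifts to $D^\circ$, and the lift has a limit $x''\in D$. The weight filtration at $x''$ induces the monodromy filtration of $N'$ on $\mathrm{Gr}^W_4$. So $F^3$ has weight $6$ there, that is, $d(x'')=3$. ∎

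## 4. Examples

By a *Tyurin degeneration* we mean a semistable degeneration with central fibre $X_1\cup X_2$. Here the $X_i$ are smooth projective threefolds, and they meet along a smooth K3 surface that is anticanonical in both.

*Case 1.* The bound is attained.

Consider the quintics
$$x_0F_4+tF_5=0$$
with $F_4$ and $F_5$ general. A small resolution of the total space is a Tyurin degeneration. Its components are a quartic threefold and the blow-up of $\mathbf P^3$ along a curve of type $(4,5)$. The double surface is the quartic $R=\{x_0=F_4=0\}$.

Steenbrink's complex gives $\mathrm{Gr}^W_4=H^2_{\mathrm{prim}}(R)(-1)$, of rank $21$. Since $R$ is a general quartic surface, these limits sweep out a type II subset of $Z$ of dimension $19$. By Lemma 2.2, every divisor dominating a component that contains this subset has $b\ge19$. So the number $19$ in Theorem 3.2 cannot be lowered.

*Case 2.* Other divisors exceed the bound.

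In Case 1, let the quartic threefold acquire one node at a point where $x_0F_5\ne0$. The Tyurin divisor then meets a conifold divisor. Let $N_1$ and $N_2$ be the two commuting monodromy logarithms.

The surface $R$ stays smooth, so $N_2$ acts by zero on $\mathrm{Gr}_2^{W(N_1)}$ and $\mathrm{Gr}_4^{W(N_1)}$. The third cohomology of the quartic threefold is a summand of $\mathrm{Gr}_3^{W(N_1)}$, and $N_2$ has rank one on it. Hence $\mathrm{Gr}_4$ of the weight filtration of $N_1+N_2$ has rank $22$.

Blowing up the corner gives a divisor of type $\mathrm{II}_{20}$. Thus the bound does not hold for all type II degenerations, and a choice of divisor as in Theorem 3.2 is necessary.

*Case 3.* Type II without Tyurin degenerations.

Let $\mu_5$ act on $\mathbf P^4$ by $x_j\mapsto\zeta^jx_j$. A general invariant quintic is smooth, and the action on it is free and preserves the volume form. The quotient $X$ is a Calabi–Yau threefold with $\pi_1(X)=\mathbf Z/5$.

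**Proposition 4.1.** *The deformation family of $X$ has degenerations of type II. It has no Tyurin degeneration.*

*Proof.* Take
$$F_4=x_0^4+x_1^3x_2+x_2^3x_4+x_4^3x_3+x_3^3x_1$$
and a general invariant quintic $F_5$. The pencil $x_0F_4+tF_5$ is invariant. Its central fibre is a union of two smooth Fano threefolds that meet transversely along a smooth K3 surface.

The limit of the volume form has a nonzero holomorphic residue on this surface, so the pencil has type II. The cohomology of the quotient is the invariant part, and it contains $F^3$. So the quotient family has type II as well.

Now suppose that a Tyurin degeneration $X_1\cup_RX_2$ has general fibre $X_t$ with a surjection $\chi:\pi_1(X_t)\to\mathbf Z/5$. The manifold $X_t$ is obtained by gluing the complements of tubular neighbourhoods of $R$ in $X_1$ and $X_2$ along a circle bundle over $R$. Let $\gamma$ be the class of the circle.

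Suppose first that $\chi(\gamma)\ne0$. Let $C\subset X_1$ be a curve. Make the cycle $C$ transverse to $R$ and remove small discs around the intersection points. This shows that $(R\cdot C)\,\gamma=0$ in $H_1(X_1\setminus R)$. So $5$ divides $-K_{X_1}\cdot C$ for every curve $C$. But $K_{X_1}=-R$ is not nef, and the cone theorem gives a curve with $0<-K_{X_1}\cdot C\le4$. This is a contradiction.

Suppose next that $\chi(\gamma)=0$. Then $\chi$ descends to $\pi_1(X_1)$ and $\pi_1(X_2)$, and by van Kampen's theorem it is nonzero on one of them. We obtain a connected étale cover of degree five of that component. Since $R$ is simply connected, the cover has a smooth anticanonical divisor with five connected components. The reduced boundary of a projective dlt log Calabi–Yau pair has at most two connected components [Ko2, Proposition 4.37]. This is again a contradiction. ∎

*Remark.* Theorem 3.2 applies to this family, although none of its degenerations has a Tyurin model. The obstruction comes from the fundamental group. We do not know whether a simply connected family with a type II limit of K3 type must have a Tyurin degeneration.
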